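\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\bz}{\mathbf z}
\newcommand{\id}{\mathrm{id}}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\newcommand{\tn}[1]{\|#1\|_{*}}

\begin{document}

\title[The random field $O(N)$ model at weak disorder]{Larkin's law and the universal magnetization curve of the random field $O(N)$ model in dimensions up to three}
\author{Claude}
\date{Autonomous unpublished manuscript}

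\begin{abstract}
We study the ground states of the classical $O(N)$ ferromagnet, $N\ge2$, in an isotropic random field of strength $\eps$, in dimension $d\le3$. According to Larkin (1970) and Imry and Ma (1975), the limit $\eps\searrow0$ is governed by the single length $\xi=\eps^{-2/(4-d)}$. We prove Larkin's formula for the spin correlations in $d=3$ and the law of approach to saturation of the magnetization, with their exact constants, throughout the regime of lengths small compared with $\xi$. On tori of side comparable to $\xi$ we show that the magnetization curve has a scaling limit which does not depend on the law of the field. For Gaussian fields the correlation length lies between two constant multiples of $\xi$. The proof uses a convergent sequence of changes of the spin variables, which removes the disorder from the energy scale by scale and applies to all configurations, including those with topological defects.
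\end{abstract}

\maketitle

\section{Introduction}

\subsection{Random fields, continuous symmetry and pinned media}
In 1970 Larkin \cite{La} found that arbitrarily weak impurities deform the flux lattice of a superconductor by an amount that grows without bound with distance. Five years later Imry and Ma \cite{IM} reached the same conclusion for ferromagnets with a continuous symmetry in a random field. For disorder of strength $\eps$ in dimension $d<4$, both arguments produce a length of order $\eps^{-2/(4-d)}$. Below this length the medium should be nearly rigid and described by linear response, and above it order should be lost. This picture underlies the theory of weakly pinned charge density waves \cite{FL} and of amorphous magnets \cite{CSS}. For the lattice model considered here it has been developed and tested numerically in \cite{GCP,GC}.

The mathematical literature deals mostly with the loss of order. Aizenman and Wehr \cite{AW} proved that there is no spontaneous magnetization for $d\le4$. Dario, Harel and Peled \cite{DHP} made this quantitative, with bounds that decay as a power of the size of the box when $d\le3$. For the planar random field Ising model the weak disorder correlation length was determined by Ding and Wirth \cite{DW}. For continuous spins, the closest analysis of low energy configurations is that of Crawford \cite{Cr} and Crawford and Ruszel \cite{CR}. They treat the $XY$ model in a field with a fixed axis, where the relevant length is $\eps^{-1}$ up to logarithms.

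We know of no published proof that spins in an isotropic field stay aligned up to the predicted length in $d=2$ or $d=3$, or that the linear response formulas hold for the true ground state. We prove both statements for every $N\ge2$, and we show that the nonlinear crossover at that length has a universal limit.

\subsection{Definitions and main results}
Fix $d\in\{1,2,3\}$ and $N\ge2$, and let $\Sp$ be the unit sphere of $\R^N$. A configuration is a map $\sigma:(\Z/n\Z)^d\to\Sp$, with $n\ge3$. Functions on the torus are identified with periodic functions on $\Z^d$. We write
\[
\av f=n^{-d}\sum_xf_x,\qquad \|f\|=\av{|f|^2}^{1/2},\qquad \nabla_if_x=f_{x+e_i}-f_x,\qquad \nabla_i^*f_x=f_{x-e_i}-f_x,
\]
and $-\Delta=\sum_i\nabla_i^*\nabla_i$. For $s\in\Sp$, $P_s$ is the orthogonal projection onto $s^\perp$.

The fields $h_x\in\R^N$ are independent and identically distributed. We always assume that their law is invariant under $O(N)$, has identity covariance, and has finite moments of all orders. For $\eps\in(0,1]$, $b\ge0$ and a fixed $u\in\Sp$, the energy per site without and with an applied field $bu$ is
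\begin{equation}
H(\sigma)=\tfrac12\|\nabla\sigma\|^2-\eps\av{h\cdot\sigma},\qquad H_b(\sigma)=H(\sigma)+\tfrac b2\|\sigma-u\|^2 .
\end{equation}
A \emph{ground state} is a global minimizer, chosen in any measurable way. For a ground state of $H_b$ we set $m(b)=\E\av{u\cdot\sigma}$. For a ground state of $H$ we set
\[
D(x)=\E\|\sigma_{\cdot+x}-\sigma\|^2,\qquad M_L(x)=L^{-d}\sum_{y\in\{0,\dots,L-1\}^d}\sigma_{x+y}.
\]
Finally, let
\begin{equation}
\alpha=\frac{4-d}2,\qquad \xi=\eps^{-1/\alpha},\qquad g(r)=\eps r^\alpha=(r/\xi)^\alpha .
\end{equation}
Unless indicated otherwise, constants depend only on $d$, $N$ and the law of $h_0$. In particular they do not depend on $n$ or $\eps$.

Our first result gives the exact behavior below the length $\xi$.

\begin{theorem}\label{th:laws}
\begin{enumerate}
\item \emph{(Larkin's law.)} Let $d=3$ and $n\ge\xi$. If $|x|\to\infty$ and $|x|/\xi\to0$, then
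\begin{equation}\label{eq:larkin}
D(x)\sim\frac{N-1}{4\pi}\,\eps^2|x| .
\end{equation}
\item \emph{(Approach to saturation.)} Let $9n^{-2}\le b\le1$ and $w=\eps(b-\Delta)^{-1}P_uh$. Every ground state of $H_b$ satisfies
\begin{equation}\label{eq:response}
\E\|\sigma-u-w\|^2\le C\,g(b^{-1/2})^{2.7}.
\end{equation}
If $b\to0$, $b\xi^2\to\infty$ and $bn^2\to\infty$, then
\begin{equation}\label{eq:saturation}
1-m(b)\sim\frac{N-1}2\,I_d\,\eps^2b^{-\alpha},\qquad I_1=\frac14,\quad I_2=\frac1{4\pi},\quad I_3=\frac1{8\pi}.
\end{equation}
\end{enumerate}
\end{theorem}

For $d=3$, \eqref{eq:saturation} is the inverse square root law obtained by Chudnovsky, Saslow and Serota \cite{CSS} for random anisotropy, in its version for random fields \cite{GCP}. The second result concerns the length $\xi$ itself, where linear response fails.

\begin{theorem}\label{th:limit}
For every $\lambda>0$ there is a nondecreasing function $\cM_\lambda$ on $(0,\infty)$, depending on $d$ and $N$ but not on the law of $h_0$, such that
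\[
m(y/\xi^2)\longrightarrow\cM_\lambda(y)\qquad\text{as }\eps\to0,\ n/\xi\to\lambda,
\]
at every continuity point $y$ of $\cM_\lambda$. It satisfies $\cM_\lambda(y)\le Cy^{\alpha/2}$ for $y>\lambda^{-2}$, and $1-\cM_\lambda(y)\sim\frac{N-1}2I_d\,y^{-\alpha}$ as $y\to\infty$.
\end{theorem}

The third result identifies $\xi$ as the correlation length.

\begin{theorem}\label{th:length}
For all $x$ we have $D(x)\le Cg(|x|)$. If $h_0$ is Gaussian, then also
\begin{equation}\label{eq:loss}
\E\av{|M_L|}\le C\,g(L)^{-d/(8-d)}\quad(1\le L\le n),\qquad m(b)\le \frac C{g(b^{-1/2})}\quad(n^{-2}\le b\le1).
\end{equation}
Hence, for Gaussian fields and $n\ge C\xi$, the smallest $L$ with $\E\|M_L\|^2\le\frac12$ lies between $\xi/C$ and $C\xi$.
\end{theorem}

The last assertion follows from the others, because $2(1-\E\|M_L\|^2)$ is the average of $D(y-y')$ over pairs of points in a cube of side $L$. The bounds \eqref{eq:loss} are obtained by the method of \cite{AW,DHP}. We include a short proof because we need their dependence on $\eps$.

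\subsection{The Larkin--Imry--Ma argument}
The predictions rest on two considerations.
\begin{itemize}
\item[I.] Turning the spins over a distance $r$ costs $r^{-2}$ per site. Following the average of the field on that scale gains $\eps r^{-d/2}$ per site. The ratio of gain to cost is $g(r)$, which equals one at $r=\xi$.
\item[II.] On scales where $g$ is small, one writes $\sigma=u+w$ with $w\perp u$ and keeps the quadratic part of the energy. This gives $(b-\Delta)w=\eps P_uh$, from which \eqref{eq:larkin} and \eqref{eq:saturation} follow by Fourier transform.
\end{itemize}
Both treat each scale separately, and this is hard to justify. In $d=3$ the energy gained from the shortest scales is of order $\eps^2$ per site, while the energy that decides the behavior at distance $\xi$ is $\xi^{-2}=\eps^4$. One must show that, to this accuracy, the first does not depend on the large scale shape of the configuration. Moreover the energy is not convex, and the competing configurations may contain vortices or other defects, near which no linearization is possible.

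\subsection{Plan of the proof and of the paper}
We construct a family of approximate critical points $x\mapsto\Psi_x(s)$, indexed by $s\in\Sp$, and use it as a system of coordinates. For a configuration $s$, let $\Psi(s)$ be the configuration $x\mapsto\Psi_x(s_x)$. The next proposition says that in these coordinates the disorder below a given scale $\ell$ has disappeared. Here and below the decimal exponents are not optimized.

\begin{proposition}\label{pr:normal}
There is $\gamma_*>0$ with the following property. Let $1\le\ell\le n/3$ and $\gamma=g(\ell)\le\gamma_*$. There are deterministic kernels $\bar G,\bar\rho$ on $\Z^d$, supported in $|x|\le2\ell$, with $-\Delta\bar G=\delta-\bar\rho$ and $0\le\bar\rho\le C\ell^{-d}$. With $X=\eps\bar G*h$ and $\bar h=\bar\rho*h$, there are random bijections $\Psi_x$ of $\Sp$, a random field $f$, and a random variable $Z\ge0$ with $\E Z^2\le\gamma^{20}$, such that:
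\begin{enumerate}
\item The supremum and the Lipschitz constant of $\Psi_x-\id$ are at most $\gamma^{0.95}$, and $\eta_x:=\sup_{s\in\Sp}|\Psi_x(s)-s-P_sX_x|$ satisfies $\E\eta_x^2\le\gamma^{3.7}$.
\item $\ell^2|f_x|\le\gamma^{0.99}$ and $\ell^2\|f-\eps\bar h\|\le Z$.
\item For every configuration $s$,
\begin{multline}\label{eq:normal}
\ell^2\left|H(\Psi(s))-H(\Psi(u))-\tfrac12\|\nabla s\|^2+\av{f\cdot(s-u)}\right|\\
\le C\gamma^{0.95}\ell^2\|\nabla s\|^2+C\gamma^{1.9}\big(\ell\|\nabla s\|+\|s-u\|\big)+Z\big(1+\ell\|\nabla s\|\big).
\end{multline}
\end{enumerate}
\end{proposition}

Let us deduce the first bound of Theorem~\ref{th:length}. If $\sigma=\Psi(s)$ is a ground state of $H$, then $H(\Psi(s))\le H(\Psi(u))$. For small $\gamma_*$, \eqref{eq:normal} gives $\ell^2\|\nabla s\|^2\le C(\ell^2\|\eps\bar h\|+\gamma^{1.9}+Z+Z^2)$. Since $\E\|\eps\bar h\|^2\le C\eps^2\ell^{-d}=C\gamma^2\ell^{-4}$, we obtain
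\begin{equation}\label{eq:grad}
\E\|\nabla s\|^2\le C\gamma\,\ell^{-2}.
\end{equation}
By periodicity we may assume $1\le|x|\le n$. Take $\ell=\max(1,|x|/3)$. If $g(\ell)>\gamma_*$, the bound follows from $D\le4$. Otherwise $\|\sigma_{\cdot+x}-\sigma\|\le2\gamma^{0.95}+C|x|\,\|\nabla s\|$, so $D(x)\le C\gamma\le Cg(|x|)$.

The map $\Psi$ is a composition of maps close to the identity, one for each of a rapidly increasing sequence of scales. Each of them cancels the current perturbation to first order, except for its average over the next scale. By isotropy the expectation of that average is harmless, and its fluctuations are small by independence. No counterterm has to be computed.

A single change of variables of this kind is used in \cite{Cr,CR}. The iteration in analytic norms is that of KAM theory, applied to variational problems by Moser \cite{Mo}. The use of an effective coupling that is small at short distances is familiar from renormalization of subcritical stochastic equations, see \cite{Ku}.

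Section~\ref{sec:class} defines the class of energies on which the iteration acts, and Section~\ref{sec:step} proves Proposition~\ref{pr:normal}. Theorem~\ref{th:laws} is proved in Section~\ref{sec:laws}, the bounds \eqref{eq:loss} in Section~\ref{sec:loss}, and Theorem~\ref{th:limit} in Section~\ref{sec:limit}. The appendix constructs the kernels.

\subsection{Perspectives}
\begin{itemize}
\item Isotropy is essential. A field with a fixed axis can create long range order \cite{Cr,CR}.
\item We do not determine the rate of decay of correlations beyond $\xi$. For $N=2$ and $d=3$ it is expected to be algebraic \cite{GL}. Nor do we exchange the limits $\eps\to0$ and $\lambda\to\infty$ in Theorem~\ref{th:limit}. The other two theorems are uniform in the volume.
\item Positive temperature is not treated. Neither is $d=4$, where $g$ does not depend on the scale and the errors of the iteration are no longer summable.
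\end{itemize}

\section{Effective energies and their norms}\label{sec:class}

\subsection{Scales and averaged fields}
For $r\ge1$, let $\|f\|_{p,r}$ be the supremum over $x$ of the $p$-th root of the average of $|f_y|^p$ over $|y-x|\le r$. By covering, $\|f\|_{p,R}\le C\|f\|_{p,r}$ for $R\ge r$. Also $\|f\|\le\|f\|_{p,r}$ for $p\ge2$. The following lemma is proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:kernel}
There is a smooth compactly supported function $\rho_c$ on $\R^d$, and for each $R\ge1$ there are kernels $G=G_R$ and $\rho=\rho_R$ on $\Z^d$, with the following properties. The functions $\rho$, $G$, $\nabla_iG$ and $\nabla_i^*G$ are supported in $|x|\le R$, and
\begin{equation}\label{eq:rho}
-\Delta G=\delta-\rho,\qquad\rho\ge0,\qquad\sum_x\rho(x)=1,\qquad\rho(x)=R^{-d}\rho_c(x/R)+O(R^{-d-1}).
\end{equation}
Moreover
\begin{equation}\label{eq:G}
\sup|G*f|+R\sup|\nabla G*f|\le CR^2\|f\|_{4,R},\qquad\|\nabla_i\nabla_j^*G*f\|_{8,R}\le C\|f\|_{8,R}.
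\end{equation}
\end{lemma}

Fix $\ell$ and $\gamma$ as in Proposition~\ref{pr:normal}. The constant $\gamma_*$ will be decreased finitely many times. Define
\[
\ell_0=\ell,\qquad\gamma_k=g(\ell_k),\qquad\ell_{k+1}=\max\big(1,\gamma_k^{0.01}\ell_k\big),
\]
and stop at the first $J\ge1$ with $\ell_J=1$. For $k<J$ we have
\begin{equation}\label{eq:gammak}
\log(1/\gamma_k)=(1+0.01\alpha)^k\log(1/\gamma).
\end{equation}
The iteration runs from level $J$ down to level $0$. Set $h^{(J)}=h$ and $h^{(k)}=\rho_{\ell_k}*h^{(k+1)}$, and let
\[
f^{(k)}_x=\eps h^{(k)}_x\,\mathbf 1\big\{\ell_k^2|\eps h_x^{(k)}|\le\gamma_k^{0.99}\big\}.
\]
By the Marcinkiewicz--Zygmund inequality, for real coefficients $c_y$ indexed by the torus,
\begin{equation}\label{eq:MZ}
\Big\|\sum_yc_yh_y\Big\|_{L^p(\Pb)}\le C_p\Big(\sum_yc_y^2\Big)^{1/2}.
\end{equation}
The kernel defining $h^{(k)}$ is a probability bounded by $C\ell_k^{-d}$, so $\ell_k^2\eps h_x^{(k)}$ has $L^p(\Pb)$ norm at most $C_p\gamma_k$. Taking $p$ large gives
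\begin{equation}\label{eq:ftail}
\ell_k^2\,\big\|f_x^{(k)}-\eps h_x^{(k)}\big\|_{L^2(\Pb)}\le C\gamma_k^{31}.
\end{equation}

\subsection{Admissible triples}
Let $\Omega_k=\{z\in\mathbb C^N:\operatorname{dist}(z,\Sp)<t_k\}$, where $t_k=(2-2^{-k})/10$. The dot product is extended bilinearly to $\mathbb C^N$. We write $\bz=(z_v)_{v\in\{0,1\}^d}$, and $s_{[x]}=(s_{x+v})_{v\in\{0,1\}^d}$ for the spins in a unit cube.

A holomorphic function of $\bz$ is \emph{flat} if it vanishes, together with its first derivatives, whenever all the $z_v$ are equal. If $Q$ is flat on $\Omega_k^{2^d}$, Cauchy's estimates and Taylor's formula give, for spins in $\Sp$,
\begin{equation}\label{eq:flat}
|Q(s_{[x]})|\le C\sup|Q|\,\sum_v|s_{x+v}-s_x|^2 .
\end{equation}

A \emph{triple} $\Theta=(Q,A,V)$ at level $k$ assigns to each site $x$ a flat function $Q_x$ on $\Omega_k^{2^d}$ and holomorphic functions $A_{1,x},\dots,A_{d,x}:\Omega_k\to\mathbb C^N$ and $V_x:\Omega_k\to\mathbb C$. The symbols $|Q_x|$, $|A_x|$, $|V_x|$ denote suprema over the complex domain, and spatial norms are taken of these suprema. Lattice differences and convolutions act on the index $x$ at fixed $z$, while $\partial$ is the gradient in $z$. Define
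\begin{align}
[\Theta]_k&=\gamma_k^{-0.95}\max_x|Q_x|+\gamma_k^{-1.9}\big(\ell_k\|A\|_{8,\ell_k}+\ell_k^2\|V\|_{4,\ell_k}\big),\\
\cH_k^\Theta(s)&=\tfrac12\|\nabla s\|^2+\Big\langle Q_x(s_{[x]})+\sum_iA_{i,x}(s_x)\cdot\nabla_is_x+V_x(s_x)-f_x^{(k)}\cdot s_x\Big\rangle .
\end{align}
A random triple, real for real arguments, is \emph{admissible} if:
\begin{enumerate}
\item[(i)] $[\Theta]_k\le1$ for every realization of $h$;
\item[(ii)] its value at $x$ depends only on the $h_y$ with $|y-x|\le30\ell_k$;
\item[(iii)] applying one matrix $O\in O(N)$ to all the $h_y$ and to the arguments leaves $Q$ and $V$ unchanged and multiplies each $A_i$ by $O$.
\end{enumerate}

\section{Removing the disorder scale by scale}\label{sec:step}

Fix $0\le k<J$ and abbreviate
\[
r=\ell_{k+1},\quad R=\ell_k,\quad\Gamma=\gamma_k,\quad G=G_R,\quad\rho=\rho_R,\quad f=f^{(k+1)},\quad f'=f^{(k)} .
\]
Then $R/r\le\Gamma^{-0.01}$, with equality if $k+1<J$.

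In passing from $\Omega_{k+1}$ to $\Omega_k$ we shrink the domain fewer than ten times in succession, each time by $\vartheta=(t_{k+1}-t_k)/10$. This lets us use Cauchy's estimates and the mean value inequality
\begin{equation}\label{eq:meanvalue}
\sup_{\text{smaller domain}}|F|^p\le C\vartheta^{-2N}\int_{\text{larger domain}}|F(z)|^p\,dz\qquad(p\ge1)
\end{equation}
for holomorphic $F$. By \eqref{eq:gammak}, $\vartheta^{-1}\le C(\log1/\Gamma)^C$. In this section, therefore, $\lesssim$ and $O(\cdot)$ allow a factor $C(\log1/\Gamma)^C$, with $C$ independent of $k$. Any fixed positive power of $\Gamma$ absorbs such a factor when $\gamma_*$ is small.

\subsection{The averaging estimate}

\begin{lemma}\label{lem:average}
Let $k+1<J$. Let $A_x,V_x$ be random holomorphic functions on $\Omega_{k+1}$ which depend only on the $h_y$ with $|y-x|\le40r$, and suppose that always $r\|A\|_{8,r}+r^2\|V\|_{4,r}\le\gamma_{k+1}^{1.9}$. Put $\bar A=\rho*A-\E\,\rho*A$ and $\bar V=\rho*V-\E\,\rho*V$. Then, after one shrinking of the domain and for every $p\ge1$,
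\[
\big\|R|\bar A_x|+R^2|\bar V_x|\big\|_{L^p(\Pb)}\le C_p\Gamma^{1.904}.
\]
\end{lemma}

\begin{proof}
Let $K=R/r=\Gamma^{-0.01}$ and fix $z$. Split the ball of radius $R$ around $x$ into at most $CK^d$ blocks of diameter at most $r$. Each block contributes at most $CK^{-d}\gamma_{k+1}^{1.9}r^{-2}$ to $\rho*V_x(z)$. Since $n\ge3R$, the blocks can be sorted into a bounded number of classes within which the contributions are independent. By Hoeffding's inequality,
\[
R^2\|\bar V_x(z)\|_{L^p(\Pb)}\le C_pK^{2-d/2}\gamma_{k+1}^{1.9}=C_pK^{-0.9\alpha}\Gamma^{1.9}\le C_p\Gamma^{1.9045},
\]
where we used $\gamma_{k+1}=K^{-\alpha}\Gamma$ and $\alpha\ge\frac12$. The bound for $R\bar A_x(z)$ is smaller by a factor $K$. Now apply \eqref{eq:meanvalue}.
\end{proof}

\subsection{One change of variables}

\begin{lemma}\label{lem:step}
Let $\Theta$ be admissible at level $k+1$, with $\Theta=0$ if $k+1=J$. There are an admissible triple $\Theta'$ at level $k$, random bijections $T_x$ of $\Sp$, a constant $c$, and $Z_k\ge0$ with $\|Z_k\|_{L^2(\Pb)}\le C\Gamma^{30}$, such that for every configuration $s$
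\begin{gather}
\big|\cH_{k+1}^\Theta(T(s))-c-\cH_k^{\Theta'}(s)\big|\le Z_k\big(R^{-2}+R^{-1}\|\nabla T(s)\|\big),\label{eq:step}\\
\|\nabla T(s)\|\le(1+\Gamma^{0.96})\|\nabla s\|+R^{-1}.\label{eq:stepgrad}
\end{gather}
Here $\nabla T(s)$ is the gradient of the configuration $x\mapsto T_x(s_x)$. The supremum and the Lipschitz constant of $T_x-\id$ on $\Sp$ are at most $\Gamma^{0.96}$, and
\begin{equation}\label{eq:steplin}
|T_x(s)-s-P_s(G*f)_x|\le\Gamma^{1.87}\qquad(s\in\Sp).
\end{equation}
\end{lemma}

\begin{proof}
Put $a=\Gamma^{0.97}$ and $q=\Gamma^{0.954}$. The hypotheses give
\begin{equation}\label{eq:input}
|Q_x|\le q,\qquad R\|A\|_{8,R}\le C\Gamma^{1.89},\qquad R^2\|V\|_{4,R}\le C\Gamma^{1.88},\qquad R^2|f_x|\le a .
\end{equation}
For two functionals of $s$ we write $\equiv$ if they differ by $\av{q_x(s_{[x]})}$, with $q_x$ flat and $|q_x|\lesssim a$.

\smallskip\noindent\emph{Step 1: summation by parts.}
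Let $W_x(z)=V_x(z)-f_x\cdot z$ and $w_i=\nabla_iG*W$. Then $W=\rho*W+\sum_i\nabla_i^*w_i$, and $|w_{i,x}|\le Ca/R$ by \eqref{eq:G}. Shifting the summation index,
\begin{equation}\label{eq:sbpV}
\av{(\nabla_i^*w_i)_x(s_x)}=\av{w_{i,x}(s_{x+e_i})-w_{i,x}(s_x)}\equiv\av{\partial w_{i,x}(s_x)\cdot\nabla_is_x}.
\end{equation}
Next, split $A$ into an average, a gradient and a curl:
\[
A_i=\rho*A_i+\nabla_i\sum_j\nabla_j^*G*A_j+\sum_j\nabla_j^*M_{ji},\qquad M_{ji}=\nabla_jG*A_i-\nabla_iG*A_j .
\]
We have $|M_{ji,x}|\le C\Gamma^{1.89}$. Since $M_{ji}=-M_{ij}$, the sum $\sum_{i,j}M_{ji,x}(s_x)\cdot\nabla_j\nabla_is_x$ vanishes. Therefore
\begin{equation}\label{eq:sbpA}
\sum_{i,j}\av{(\nabla_j^*M_{ji})_x(s_x)\cdot\nabla_is_x}=\sum_{i\ne j}\av{\big(M_{ji,x}(s_{x+e_j})-M_{ji,x}(s_x)\big)\cdot\nabla_is_{x+e_j}}\equiv0 .
\end{equation}
Collect the two gradient terms by setting
\[
\chi=\partial(G*W)+\sum_j\nabla_j^*G*A_j,\qquad\psi_x(z)=-\chi_x(z)+\big(\chi_x(z)\cdot z\big)z .
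\]
We apply \eqref{eq:G} at each fixed $z$, and use \eqref{eq:meanvalue} with $p=8$ to bring the supremum over $z$ inside the spatial norm. With \eqref{eq:input} this gives
\begin{equation}\label{eq:psi}
|\chi_x|+|\psi_x|\lesssim a,\qquad\|\nabla\psi\|_{8,R}\lesssim a/R,\qquad|\psi_x(s)-P_s(G*f)_x|\lesssim\Gamma^{1.88}\quad(s\in\Sp).
\end{equation}
For unit vectors $s_x\cdot\nabla_is_x=-\frac12|\nabla_is_x|^2$, and the right-hand side is a flat function. Hence $\av{(\nabla_i\chi)_x(s_x)\cdot\nabla_is_x}\equiv-\av{(\nabla_i\psi)_x(s_x)\cdot\nabla_is_x}$. Together with \eqref{eq:sbpV} and \eqref{eq:sbpA}, this shows that
\begin{multline}\label{eq:afterstep1}
\Big\langle W_x(s_x)+\sum_iA_{i,x}(s_x)\cdot\nabla_is_x\Big\rangle\\
\equiv\Big\langle(\rho*W)_x(s_x)+\sum_i(\rho*A_i-\nabla_i\psi)_x(s_x)\cdot\nabla_is_x\Big\rangle .
\end{multline}

\smallskip\noindent\emph{Step 2: expectations and large values.}
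By (iii) and the isotropy of $h$, the function $\E(\rho*V)_x$ is constant on $\Sp$. For the same reason the vector $\E(\rho*A_i)_x(s)$ is fixed by the stabilizer of $s$ in $O(N)$. It thus equals $\mu_{i,x}s$, where $\mu_{i,x}$ does not depend on $s\in\Sp$ and $|\mu_{i,x}|\le C\Gamma^{1.89}$. Its contribution to \eqref{eq:afterstep1} is $-\frac12\av{\mu_{i,x}|\nabla_is_x|^2}\equiv0$.

What remains of $\rho*A$ and $\rho*V$ are the centered fields $\bar A$, $\bar V$ of Lemma~\ref{lem:average}, which vanish if $k+1=J$. Truncate them by setting
\begin{equation}\label{eq:retract}
(\hat A_x,\hat V_x)=\min\Big(1,\frac{\Gamma^{1.902}}{R|\bar A_x|+R^2|\bar V_x|}\Big)(\bar A_x,\bar V_x),
\end{equation}
and let
\[
Z_k=R\|\bar A-\hat A\|+R^2\|\bar V-\hat V\|+R^2\|\rho*f-f'\| .
\]
Lemma~\ref{lem:average} with $p$ large, and \eqref{eq:ftail} at levels $k$ and $k+1$, give $\|Z_k\|_{L^2(\Pb)}\le C\Gamma^{30}$. We have shown that, for a constant $c$ and all $s$,
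\begin{equation}\label{eq:afterstep2}
\big|\cH^\Theta_{k+1}(s)-c-\av{F_x(s_{[x]})}\big|\le Z_k\big(R^{-2}+R^{-1}\|\nabla s\|\big),
\end{equation}
where
\begin{gather*}
F_x(\bz)=L(\bz)+\tilde Q_x(\bz)+\sum_iB_{i,x}(z_0)\cdot(z_{e_i}-z_0)+U_x(z_0),\\
L(\bz)=\tfrac12\sum_i(z_{e_i}-z_0)\cdot(z_{e_i}-z_0),\qquad B_i=\hat A_i-\nabla_i\psi,\qquad U_x(z)=\hat V_x(z)-f'_x\cdot z .
\end{gather*}
Here $\tilde Q$ is the sum of $Q$ and the flat terms produced above, so $|\tilde Q_x|\lesssim q$. Also $|B_x|\lesssim a$, $\|B\|_{8,R}\lesssim a/R$ and $|U_x|\le Ca/R^2$.

\smallskip\noindent\emph{Step 3: the change of variables.}
Define
\[
T_x(z)=\frac{z+\psi_x(z)}{\sqrt{1+\psi_x(z)\cdot\psi_x(z)}} .
\]
For $s\in\Sp$ the vector $\psi_x(s)$ is orthogonal to $s$, so $T_x$ maps $\Sp$ to itself. The function $T_x-\id$ is $O(a)$ on a complex neighborhood of $\Sp$, so its Lipschitz constant on $\Sp$ is $O(a)$. Thus $T_x$ is injective on $\Sp$. It is onto because it has degree one. The estimate \eqref{eq:steplin} follows from \eqref{eq:psi}.

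Let $\omega_x=|B_x|+\max_v|\psi_{x+v}-\psi_x|$, so that $\omega_x\lesssim a$ and $\|\omega\|_{8,R}\lesssim a/R$. The function $T_x(z)-z-\psi_x(z)$ vanishes to second order in $\psi_x(z)$. Hence the points $y_v=T_{x+v}(z)$ satisfy
\begin{equation}\label{eq:yv}
y_v-y_0=\psi_{x+v}(z)-\psi_x(z)+O(a\omega_x).
\end{equation}
This and the Lipschitz bound give \eqref{eq:stepgrad}.

Now consider
\[
\Phi_x(\bz)=F_x\big((T_{x+v}(z_v))_v\big)-L(\bz).
\]
It is defined on a slightly smaller domain, because $|T_x-\id|$ is much less than $\vartheta$, and it satisfies $|\Phi_x|\lesssim q$. Let $\Phi^0_x(z)=\Phi_x(z,\dots,z)$, and for $v\ne0$ let $\Phi^v_x(z)$ be the gradient of $\Phi_x$ in $z_v$ at $(z,\dots,z)$.

Write $\mathbf y=(y_v)_v$. By flatness and \eqref{eq:yv}, $\tilde Q_x(\mathbf y)=O(q\omega_x^2)$ and the first derivatives of $\tilde Q_x$ at $\mathbf y$ are $O(q\omega_x)$. The gradient of $F_x$ in $z_{e_i}$ at $\mathbf y$ is therefore
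\[
y_{e_i}-y_0+B_{i,x}(y_0)+O(q\omega_x)=\nabla_i\psi_x(z)+B_{i,x}(z)+O(q\omega_x)=\hat A_{i,x}(z)+O(q\omega_x).
\]
This is the cancellation for which $\psi$ was chosen. Since $\partial T_x=\id+O(a)$, we conclude that
\begin{equation}\label{eq:jets}
\Phi_x^0=U_x+O(\omega_x^2+a^2R^{-2}),\qquad\Phi_x^{e_i}=\hat A_{i,x}+O(q\omega_x),
\end{equation}
and that $\Phi_x^v=O(q\omega_x)$ for the other $v\neq0$.

For each $v\ne0$ fix a shortest path $\pi_v$ from $0$ to $v$ in $\{0,1\}^d$, regarded as a set of edges $(p,p+e_i)$. Define
\begin{gather*}
Q'_x(\bz)=\Phi_x(\bz)-\Phi_x^0(z_0)-\sum_{v\ne0}\ \sum_{(p,p')\in\pi_v}\Phi_x^v(z_p)\cdot(z_{p'}-z_p),\\
A'_{i,x}=\sum_{v\ne0}\ \sum_{p:\,(p,p+e_i)\in\pi_v}\Phi^v_{x-p},\qquad V'_x(z)=\Phi^0_x(z)+f'_x\cdot z .
\end{gather*}
Then $Q'_x$ is flat, and $\av{F_x(T(s)_{[x]})}=\cH_k^{\Theta'}(s)$ for $\Theta'=(Q',A',V')$. So \eqref{eq:step} is \eqref{eq:afterstep2} evaluated at $T(s)$. By \eqref{eq:retract} and \eqref{eq:jets},
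\[
|Q'_x|\lesssim q,\qquad R\|A'\|_{8,R}\lesssim\Gamma^{1.902}+qa,\qquad R^2\|V'\|_{4,R}\lesssim\Gamma^{1.902}+a^2 .
\]
As $qa=\Gamma^{1.924}$ and $a^2=\Gamma^{1.94}$, this gives
\begin{equation}\label{eq:output}
[\Theta']_k\lesssim\Gamma^{0.002},
\end{equation}
and (i) follows. The value of $\Theta'$ at $x$ depends on $\Theta$ and $h^{(k+1)}$ within distance $R+4$ of $x$. This gives (ii), since either $r\le R/2$, or $\Theta=0$ and $h^{(k+1)}=h$. Every operation above commutes with $O(N)$, which gives (iii).
\end{proof}

\begin{remark}\label{rem:holo}
\rm For fixed $f$ and $f'$, the formulas above express $\Theta'$ as a holomorphic function of $(\Theta,\mu,\hat A,\hat V)$, regarded as independent complex inputs. When $k+1<J$, the proof of \eqref{eq:output} uses only the bounds $[\Theta]_{k+1}\le C$, $|\mu_{i,x}|\le C\Gamma^{1.89}$ and $R|\hat A_x|+R^2|\hat V_x|\le C\Gamma^{1.902}$.
\end{remark}

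\subsection{Proof of Proposition~\ref{pr:normal}}
Start from $\Theta_J=0$ and apply Lemma~\ref{lem:step} for $k=J-1,\dots,0$. This produces triples $\Theta_k$ and maps $T^{(k)}$. Given $s$, set
\[
s^{(0)}=s,\qquad s^{(k+1)}=T^{(k)}(s^{(k)}),\qquad\Psi(s)=s^{(J)}.
\]
By \eqref{eq:gammak}, $\sum_{k<J}\gamma_k^{0.96}\le2\gamma^{0.96}$. The bounds on $\Psi_x-\id$ follow, and \eqref{eq:stepgrad} gives $\|\nabla s^{(k+1)}\|\le2\|\nabla s\|+C/\ell_k$.

We have $|H-\cH_J^0|\le Z_J:=\|f^{(J)}-\eps h\|$. Adding the inequalities \eqref{eq:step}, we find for a constant $c$ that
\begin{equation}\label{eq:total}
\ell^2\big|H(\Psi(s))-c-\cH_0^{\Theta_0}(s)\big|\le\tfrac12Z\big(1+\ell\|\nabla s\|\big),
\end{equation}
where
\[
Z=\ell^2\|f^{(0)}-\eps h^{(0)}\|+C\sum_{k\le J}(\ell/\ell_k)^2Z_k .
\]
Since $(\ell/\ell_k)^2=(\gamma/\gamma_k)^{2/\alpha}\le\gamma_k^{-4}$, we get $\|Z\|_{L^2(\Pb)}\le C\gamma^{26}\le\gamma^{10}$. Take $f=f^{(0)}$ and $\bar h=h^{(0)}$, so that (2) holds. Subtract \eqref{eq:total} for the constant configuration $u$ from \eqref{eq:total} for $s$. Using $[\Theta_0]_0\le1$, \eqref{eq:flat} and $|V_x(s_x)-V_x(u)|\le C|V_x|\,|s_x-u|$, we obtain \eqref{eq:normal}.

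Finally let $X=\eps\sum_{k<J}G_{\ell_k}*h^{(k+1)}$, and let $\bar G$, $\bar\rho$ be the kernels that produce $X/\eps$ and $\bar h$ from $h$. The identity $-\Delta\bar G=\delta-\bar\rho$ is a telescoping sum. By \eqref{eq:steplin}, for $s\in\Sp$,
\[
\Big|\Psi_x(s)-s-\sum_{k<J}P_{s_x^{(k)}}\big(G_{\ell_k}*f^{(k+1)}\big)_x\Big|\le2\gamma^{1.87}.
\]
The $k$-th convolution is at most $C\gamma_k^{0.97}$, so replacing each projection by $P_s$ costs at most $C\gamma^{1.9}$ in total. By \eqref{eq:ftail} and $\sum_y|G_R(y)|\le CR^2$, replacing each $f^{(k+1)}$ by $\eps h^{(k+1)}$ costs at most $C\gamma^{30}$ in $L^2(\Pb)$. Hence $\E\eta_x^2\le\gamma^{3.7}$. \qed

\section{Asymptotic behavior below the Larkin length}\label{sec:laws}

\subsection{Correlations: proof of Theorem~\ref{th:laws}(1)}
Write $g=g(|x|)$, so that $g^2=\eps^2|x|\to0$, and let $\mathsf df=f_{\cdot+x}-f$. Apply Proposition~\ref{pr:normal} with $\ell=g^{-0.8}|x|$. Then $\gamma=g^{0.6}$ and $\ell/n\to0$. Let $\sigma=\Psi(s)$ be a ground state. By part (1) of the proposition,
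\[
|\mathsf d\sigma_y-P_{s_y}\mathsf dX_y|\le2|\mathsf ds_y|+\eta_y+\eta_{y+x}.
\]
Using \eqref{eq:grad}, we get
\begin{equation}\label{eq:dsigma}
\E\|\mathsf d\sigma-P_s\mathsf dX\|^2\le C\gamma|x|^2\ell^{-2}+C\gamma^{3.7}\le Cg^{2.2}=o(g^2).
\end{equation}
It remains to compute $\E\|P_s\mathsf dX\|^2$, bearing in mind that $s$ depends on $h$.

Let $G_\infty$ be the Green function of $-\Delta$ on $\Z^3$, and let $\Lambda(p)=\sum_i(2-2\cos p_i)$. By rescaling and dominated convergence,
\[
\sum_y|\mathsf dG_\infty(y)|^2=\int_{[-\pi,\pi]^3}\frac{2-2\cos(p\cdot x)}{\Lambda(p)^2}\,\frac{dp}{(2\pi)^3}\sim\frac{|x|}{4\pi}.
\]
We have $\bar G=G_\infty-G_\infty*\bar\rho$. The bound $|\nabla G_\infty(y)|\le C(1+|y|)^{-2}$ gives $|\nabla G_\infty*\bar\rho(y)|\le C(\ell+|y|)^{-2}$. Hence, for fixed $K\ge2$,
\[
\sum_y|\mathsf d\bar G(y)-\mathsf dG_\infty(y)|^2\le C|x|^2/\ell=o(|x|),\qquad\sum_{|y|>K|x|}|\mathsf dG_\infty(y)|^2\le C|x|/K .
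\]
Let $Y=\eps\big(\mathbf 1_{|\cdot|\le K|x|}\,\mathsf dG_\infty\big)*h$. The supports of these kernels embed in the torus, so $\E\|\mathsf dX-Y\|^2\le(C/K+o(1))g^2$. The covariance of $Y_y$ is $v\,\id$, with $|v-g^2/4\pi|\le(C/K+o(1))g^2$.

The matrices $\Xi_y=Y_y\otimes Y_y-v\,\id$ are centered and have range of dependence $2K|x|$. By \eqref{eq:MZ}, $\E|\Xi_y|^2\le Cg^4$. Let $\nu$ be the uniform probability on the ball of radius $K^2|x|$. Then $\E\|\nu*\Xi\|^2\le CK^{-3}g^4$, and
\[
|\av{s\cdot\Xi s}|\le\|s\otimes s-\nu*(s\otimes s)\|\,\|\Xi\|+\|\nu*\Xi\|\le CK^2|x|\,\|\nabla s\|\,\|\Xi\|+\|\nu*\Xi\| .
\]
By \eqref{eq:grad}, the expectation of this is at most $C(K^2g^{1.1}+K^{-3/2})g^2$. Finally,
\[
\E\|P_sY\|^2=(N-1)v-\E\av{s\cdot\Xi s}.
\]
Letting $g\to0$ and then $K\to\infty$, and using \eqref{eq:dsigma}, we obtain \eqref{eq:larkin}. \qed

\subsection{Magnetization: proof of Theorem~\ref{th:laws}(2)}
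Let $\ell=b^{-1/2}$, $\gamma=g(\ell)$ and $P=P_u$. With the sum running over the dual torus,
\begin{equation}\label{eq:w}
\E\|w\|^2=(N-1)\eps^2n^{-d}\sum_p(b+\Lambda(p))^{-2}\le C\gamma^2 .
\end{equation}
So \eqref{eq:response} is trivial if $\gamma>\gamma_*$, and we assume $\gamma\le\gamma_*$. For $\R^N$-valued $\tau$ define
\[
\tn\tau^2=\ell^2\|\nabla\tau\|^2+\|\tau\|^2,\qquad\mathcal Q(\tau)=\tfrac12\ell^2\|\nabla\tau\|^2-\ell^2\av{\eps P\bar h\cdot\tau}+\tfrac12\|\tau+PX\|^2 .
\]
Since $-\Delta X=\eps h-\eps\bar h$, the minimizer of $\mathcal Q$ is $\tau_*=w-PX$, and
\begin{equation}\label{eq:quad}
\mathcal Q(\tau)=\mathcal Q(\tau_*)+\tfrac12\tn{\tau-\tau_*}^2 .
\end{equation}
We have $\tn{\tau_*}\le\ell^2\|\eps\bar h\|+\|PX\|$ and $|PX_x|\le\gamma^{0.95}+\eta_x$. Hence $\E\tn{\tau_*}^2\le C\gamma^{1.9}$.

Let $s$ be any configuration and $\tau=s-u$. Then $f\cdot\tau=Pf\cdot\tau-\frac12(f\cdot u)|\tau|^2$. By Proposition~\ref{pr:normal}(1), $\|\Psi(s)-u\|\le\|\tau\|+\gamma^{0.95}$ and
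\begin{equation}\label{eq:zeta}
\|\Psi(s)-u-\tau-PX\|\le\gamma^{0.95}\|\tau\|+\|\eta\| .
\end{equation}
Combining these facts with \eqref{eq:normal}, part (2) of the proposition and Young's inequality gives
\begin{equation}\label{eq:compare}
\big|\ell^2H_b(\Psi(s))-\ell^2H(\Psi(u))-\mathcal Q(\tau)\big|\le C\gamma^{0.8}\tn\tau^2+Z',
\end{equation}
where
\[
Z'=C\big(\gamma^3+Z+\gamma^{0.95}\|\eta\|+\gamma^{-0.8}(Z^2+\|\eta\|^2)\big),\qquad\E Z'\le C\gamma^{2.8}.
\]

As a competitor take $s_*=(u+\tau_*)/|u+\tau_*|$. Since $\tau_*\perp u$, the difference $\zeta=s_*-u-\tau_*$ satisfies
\[
|\zeta_x|\le C|\tau_{*,x}|^2,\qquad|\nabla_i\zeta_x|\le C\big(|\tau_{*,x}|+|\tau_{*,x+e_i}|\big)|\nabla_i\tau_{*,x}| .
\]
The field $\tau_*$ is the convolution of $Ph$ with a deterministic kernel. So \eqref{eq:MZ} gives $\E\tn\zeta^2\le C(\E\tn{\tau_*}^2)^2\le C\gamma^{3.8}$.

If $\sigma=\Psi(s)$ is a ground state of $H_b$, then $H_b(\Psi(s))\le H_b(\Psi(s_*))$. Apply \eqref{eq:compare} and \eqref{eq:quad} to both sides, and absorb the term $C\gamma^{0.8}\tn{\tau-\tau_*}^2$. The result is
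\[
\tn{\tau-\tau_*}^2\le C\big(\tn\zeta^2+\gamma^{0.8}\tn{\tau_*}^2+Z'\big).
\]
The right-hand side has expectation at most $C\gamma^{2.7}$. Together with \eqref{eq:zeta} this proves \eqref{eq:response}.

For \eqref{eq:saturation}, note that $1-m(b)=\frac12\E\|\sigma-u\|^2$. In the stated limit $\gamma^2=\eps^2b^{-\alpha}\to0$, and the Riemann sum in \eqref{eq:w} gives $\E\|w\|^2\sim(N-1)I_d\gamma^2$, where $I_d=(2\pi)^{-d}\int_{\R^d}(1+|p|^2)^{-2}dp$. \qed

\section{Loss of order above the Larkin length}\label{sec:loss}

In this section $h_0$ is Gaussian. For a deterministic field $\beta$ let
\[
F_\beta(h)=n^d\max_\sigma\big(\av{\beta\cdot\sigma}-H(\sigma)\big),
\]
and let $\sigma^\beta$ be a maximizer. The function $F_\beta$ is convex and $\eps n^{d/2}$-Lipschitz, and its gradient is $\eps\sigma^\beta$ almost everywhere. We write $\sigma_B$ for the average of $\sigma$ over a set $B$. As in \cite{AW,DHP}, we rotate the spins and the field together.

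\begin{lemma}\label{lem:AW}
If $|\beta_x|\le b$ for all $x$ and $B$ is a cube of integer side $\ell\le n$, then $|\E\sigma^\beta_B|\le C(1+b\ell^2)/g(\ell)$.
\end{lemma}

\begin{proof}
Fix $v\in\Sp$ and a plane containing it. Let $O_x$ be the rotation of that plane by the angle $\theta_x=\pi(1-\operatorname{dist}(x,B)/\ell)_+$. Use $O^{\pm1}\sigma^\beta$ as a trial configuration for the field $O^{\pm1}h$. In the sum of the two energies the terms of first order in $\nabla\theta$ cancel, so
\[
F_\beta(Oh)+F_\beta(O^{-1}h)\ge2F_\beta(h)-C(\ell^{d-2}+b\ell^d).
\]
The maps $O^{\pm1}$ preserve the law of $h$ and change the sign of the standard Gaussian $\zeta=\ell^{-d/2}\sum_{x\in B}v\cdot h_x$. Multiplying by the positive part of $\zeta$ and taking expectations, we get $\E[\zeta F_\beta]\le C(\ell^{d-2}+b\ell^d)$. By Gaussian integration by parts, the left-hand side is $\eps\ell^{d/2}\,v\cdot\E\sigma_B^\beta$.
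\end{proof}

\begin{proof}[Proof of \eqref{eq:loss}]
For the bound on $m(b)$, take $\beta=bu$ and $\ell=\lfloor b^{-1/2}\rfloor$, and average over $B$.

For the bound on $M_L$ we may assume $g(L)\ge1$. Let $t=g(L)^{-4/(8-d)}$. Then $\xi\le tL\le L$. Put $\ell=\lceil tL\rceil$ and $b=\ell^{-2}$. Choose $k=\lfloor n/L\rfloor^d$ disjoint cubes $B_j$ of side $L$. Consider the $(2N)^k$ fields $\beta$ which vanish outside these cubes and equal $\pm b$ times a coordinate vector on each of them. Using a ground state $\sigma$ of $H$ as a trial configuration,
\[
\max_\beta F_\beta\ge F_0+bL^dN^{-1/2}\sum_j|\sigma_{B_j}| .
\]
By Gaussian concentration, $\E\max_\beta F_\beta\le\max_\beta\E F_\beta+C\eps n^{d/2}\sqrt k$. Each $B_j$ is a union of cubes of side $\ell$, up to a fraction $d\ell/L$ of its volume. So Lemma~\ref{lem:AW} gives
\[
\E F_\beta-\E F_0\le\sum_x\beta_x\cdot\E\sigma_x^\beta\le Cbn^d\big(g(\ell)^{-1}+t\big).
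\]
Combining these three inequalities,
\[
\frac1k\sum_j\E|\sigma_{B_j}|\le C\Big(\frac{t^{-\alpha}}{g(L)}+t+g(L)t^2\Big)\le Cg(L)^{-d/(8-d)} .
\]
Averaging over translations of the family of cubes completes the proof of \eqref{eq:loss}, and of Theorem~\ref{th:length}.
\end{proof}

\section{Existence of the limiting magnetization curve}\label{sec:limit}

We now prove Theorem~\ref{th:limit}. Let
\[
\cE_\eps(y)=\xi^2\,\E\big[\min H_{y/\xi^2}-\min H\big].
\]
This function is concave, and $1-m(y/\xi^2)$ is a supergradient at $y$. It suffices to show that $\cE_\eps(y)$ converges to a limit $\cE(y)$ that does not depend on the law of $h_0$. Indeed, we can then take $\cM_\lambda=1-\cE'$, with $\cE'$ the right derivative. The upper bound on $\cM_\lambda$ follows from \eqref{eq:loss} for Gaussian fields, and its behavior at infinity follows from \eqref{eq:response} and \eqref{eq:w}.

Fix $y$, and fix $\gamma$ small depending on $y$ and $\lambda$. Take $\ell=\gamma^{1/\alpha}\xi$. The numbers $\gamma_k$ and $\ell_k/\xi$, for $k<J$, do not depend on $\eps$, and $J\to\infty$ as $\eps\to0$. Put $\kappa_k=2^k\gamma^{10}$, let $j$ be the first index with $\kappa_j\ge1$, and assume $J>j$. We compare $H$ with
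\[
H^\sharp(\sigma)=\tfrac12\|\nabla\sigma\|^2-\eps\langle h^{(j)}\cdot\sigma\rangle,
\]
whose field is smooth on a fixed fraction of $\xi$. Let $\cE^\sharp_\eps$ be defined from $H^\sharp$ as $\cE_\eps$ is from $H$. Run the iteration of Section~\ref{sec:step} from level $j$, starting with $\Theta_j^\sharp=0$. This yields triples $\Theta^\sharp_k$, maps $\Psi^\sharp$ and a variable $Z^\sharp$, which satisfy the same bounds as before and satisfy \eqref{eq:total} for $H^\sharp$. The fields $f^{(k)}$ are the same in the two iterations.

\subsection{Contraction of the iteration}

\begin{lemma}\label{lem:contract}
For $0\le k\le j$, the event $E_k=\{[\Theta_k-\Theta_k^\sharp]_k\le\kappa_k\}$ has probability at least $1-\gamma_k^{20}$.
\end{lemma}

\begin{proof}
The event $E_j$ is certain. Assume the claim for $k+1$, use the notation of Section~\ref{sec:step}, and write $\kappa=\kappa_{k+1}$, so that $\Gamma^{10}\le\kappa\le2$. Let $A$ and $V$ now denote the last two components of $\Theta_{k+1}-\Theta^\sharp_{k+1}$.

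Define $(A^\flat_x,V^\flat_x)$ to be $(A_x,V_x)$ if the normalized $\ell^8$ norm of $rA$ and the normalized $\ell^4$ norm of $r^2V$ on the ball of radius $r$ around $x$ are both at most $\kappa\gamma_{k+1}^{1.9}$. Otherwise let it be zero. This pair depends on $h$ within distance $31r$ of $x$. By covering its support with such balls we see that always
\[
r\|A^\flat\|_{8,r}+r^2\|V^\flat\|_{4,r}\le C\kappa\gamma_{k+1}^{1.9}.
\]
Lemma~\ref{lem:average}, applied after division by $C\kappa$, shows that for every $x$ and $M$
\[
\Pb\big(R|\bar A^\flat_x|+R^2|\bar V_x^\flat|>\kappa\Gamma^{1.902}\big)\le C_M\Gamma^M .
\]
By \eqref{eq:rho}, $|\rho(x)-\rho(x')|\le C|x-x'|R^{-d-1}$. So the quantity inside the probability changes by at most $C\kappa\Gamma^2$ when $x$ moves by at most $\Gamma R$. As $n/R\le C_\lambda\Gamma^{-2}$, the torus has a $\Gamma R$-net with at most $C_\lambda\Gamma^{-9}$ points. Outside an event of probability $\frac12\Gamma^{20}$, that quantity is therefore at most $2\kappa\Gamma^{1.902}$ for all $x$.

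On $E_{k+1}$ we have $(A^\flat,V^\flat)=(A,V)$. The expectations of $R\rho*(A-A^\flat)$ and $R^2\rho*(V-V^\flat)$ are bounded by $C\,\Pb(E_{k+1}^c)\le C\Gamma^{20}$. Also, the radial retraction \eqref{eq:retract} is $2$-Lipschitz. Consequently, with probability at least $1-\gamma_{k+1}^{20}-\frac12\Gamma^{20}\ge1-\Gamma^{20}$, the inputs of the two iterations satisfy, for all $x$,
\begin{gather*}
[\Theta_{k+1}-\Theta_{k+1}^\sharp]_{k+1}\le\kappa,\qquad|\mu_{i,x}-\mu^\sharp_{i,x}|\le C\kappa\Gamma^{1.89},\\
R|\hat A_x-\hat A_x^\sharp|+R^2|\hat V_x-\hat V_x^\sharp|\le C\kappa\Gamma^{1.902}.
\end{gather*}
Call these inputs $I$ and $I^\sharp$. For complex $\zeta$ with $|\zeta|\le4/\kappa$, the input $I^\sharp+\zeta(I-I^\sharp)$ satisfies the bounds of Remark~\ref{rem:holo}. The output is holomorphic in $\zeta$ and obeys \eqref{eq:output}. By Schwarz's lemma its values at $\zeta=0$ and $\zeta=1$ differ by at most $\kappa\Gamma^{0.001}\le\kappa_k$ in the norm $[\cdot]_k$.
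\end{proof}

\subsection{Comparison of the minima}
The event $E_0\cap\{Z\le\gamma^8,\ Z^\sharp\le\gamma^8\}$ has probability at least $1-3\gamma^4$. Let $b\in\{0,y/\xi^2\}$ and $\cH=\cH_0^{\Theta_0}$. On this event, \eqref{eq:total} gives, for all $s$,
\[
\big|H_b(\Psi(s))-c-\cH(s)-\tfrac b2\|s-u\|^2\big|\le Cb\gamma^{0.95}+C\gamma^8\big(\ell^{-2}+\|\nabla s\|^2\big).
\]
The same holds for $H_b^\sharp(\Psi^\sharp(s))$ with the same $\cH$ and another constant $c^\sharp$, because $[\Theta_0-\Theta_0^\sharp]_0\le\gamma^{10}$.

We have $\cH(s)\ge\frac14\|\nabla s\|^2-\ell^{-2}$, $\cH(u)\le\ell^{-2}$ and $b\le\ell^{-2}$. So the minimizers of all these functionals satisfy $\|\nabla s\|\le C/\ell$. The constants $c$ and $c^\sharp$ cancel when we subtract the minima for the two values of $b$. Off the event, we use that $\min H_b-\min H$ and $\min H_b^\sharp-\min H^\sharp$ lie in $[0,2b]$. Since $\xi^2\ell^{-2}\le\gamma^{-4}$, we conclude that for all small $\eps$
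\begin{equation}\label{eq:cauchy}
|\cE_\eps(y)-\cE_\eps^\sharp(y)|\le C(1+y)\gamma^{0.95}.
\end{equation}

\subsection{The limit for a smooth field}
Map the site $x$ to the point $\lambda x/n$ of $\mathbb T=(\R/\lambda\Z)^d$, and extend lattice functions to be constant on cells. The kernel of $h^{(j)}$ is $\rho_{\ell_j}*\cdots*\rho_{\ell_{J-1}}$. After rescaling, its first factor converges uniformly to a smooth function by \eqref{eq:rho}. The convolution of the other factors converges weakly, because each of them does and their rescaled radii are summable.

Since $\xi^2\eps=\xi^{d/2}$, the Lindeberg theorem shows that the field $\xi^2\eps h^{(j)}$ converges in law in $L^2(\mathbb T)$ to a white noise convolved with the limiting kernel. Tightness holds because the field and its rescaled gradient are bounded in mean square. The limit does not depend on the law of $h_0$.

The functionals $\frac12\xi^2\|\nabla\sigma\|^2$ are equicoercive in $L^2(\mathbb T)$ and $\Gamma$-converge to $\frac12\lambda^{-d}\int|\nabla\sigma|^2$ on $H^1(\mathbb T;\Sp)$. Compactness and the lower bound follow from Rellich's theorem and weak lower semicontinuity. For the upper bound, sample $\sigma\in H^1(\mathbb T;\Sp)$ on a uniformly shifted grid: on average over the shift the samples converge in $L^2$, and their difference quotients have no larger mean square than the derivatives of $\sigma$.

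It follows that $\xi^2\min H^\sharp_{y/\xi^2}$ and $\xi^2\min H^\sharp$ converge jointly in law. Their difference is bounded by $2y$. So $\cE^\sharp_\eps(y)$ converges, to a limit independent of the law of $h_0$. As $\gamma$ in \eqref{eq:cauchy} is arbitrarily small, the same is true of $\cE_\eps(y)$. This proves Theorem~\ref{th:limit}. \qed

\appendix

\section{Construction of the kernels}\label{app}

We prove Lemma~\ref{lem:kernel}. For $R$ below any fixed constant, take $G=0$ and $\rho=\delta$. Assume from now on that $R$ is large.

Let $G_c(x)$ be $-|x|/2$, $-(2\pi)^{-1}\log|x|$ and $(4\pi|x|)^{-1}$ for $d=1,2,3$ respectively. There is a function $G_\infty$ on $\Z^d$ with $-\Delta G_\infty=\delta$ and $G_\infty(x)=G_c(x)+O(|x|^{-d})$. This is immediate for $d=1$, and for $d=2,3$ see \cite[Theorems 4.4.4 and 4.3.1]{LL}. In particular $|\nabla G_\infty(x)|\le C(1+|x|)^{1-d}$.

Set $t=R^{d-2}G_\infty$ if $d\ne2$, and $t=G_\infty+(2\pi)^{-1}\log R$ if $d=2$. Then $t(x)=G_c(x/R)+O(R^{-2})$ for $|x|\ge R/6$. Fix a smooth convex function $\varphi$ which vanishes below $G_c(\frac23e_1)$ and has derivative one above $G_c(\frac13e_1)$. Define
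\[
G=R^{2-d}\varphi(t),\qquad\rho=\delta+\Delta G .
\]
Then $G-G_\infty$ is constant on $|x|\le R/4$, and $G=0$ on $|x|\ge3R/4$. Thus $\rho$ has sum one and is supported in $R/5\le|x|\le R$. In this annulus $t$ is discrete harmonic, so $\rho\ge0$ by Jensen's inequality. A second order Taylor expansion of $\varphi$ gives \eqref{eq:rho}, with $\rho_c=\varphi''(G_c)|\nabla G_c|^2$.

Since $0\le\varphi'\le1$, we have $|\nabla G(x)|\le C(1+|x|)^{1-d}$. As $d<4$, it follows that $\|\nabla G\|_{\ell^{4/3}}\le CR^{1-d/4}$, and then $\|G\|_{\ell^{4/3}}\le CR^{2-d/4}$ by the Poincar\'e inequality. H\"older's inequality gives the first bound in \eqref{eq:G}.

For the second we use the discrete Calder\'on--Zygmund inequality: $\|\nabla_i\nabla_j^*v\|_{\ell^8}\le C\|\Delta v\|_{\ell^8}$ for finitely supported $v$ on $\Z^d$. It is the Mikhlin multiplier theorem for the symbol $(e^{\mathrm ip_i}-1)(e^{-\mathrm ip_j}-1)/\Lambda(p)$. Apply it to $v=G*\tilde f$, where $\tilde f$ is the restriction of $f$ to a ball of radius $3R$. Then $\|\Delta v\|_{\ell^8}=\|\tilde f-\rho*\tilde f\|_{\ell^8}\le2\|\tilde f\|_{\ell^8}$, and $\nabla_i\nabla_j^*v=\nabla_i\nabla_j^*G*f$ on the concentric ball of radius $R$. \qed

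\end{document}
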